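\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,mathrsfs,times,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathbb D}
\newcommand\cD{\overline{\mathbb D}}
\newcommand\Cs{\mathscr C}
\newcommand\Dc{\mathcal D}
\newcommand\Ec{\mathcal E}
\newcommand\Fc{\mathcal F}
\newcommand\Jc{\mathcal J}
\newcommand\Lc{\mathcal L}
\newcommand\Rc{\mathcal R}
\newcommand\ba{\mathbf a}
\newcommand\bb{\mathbf b}
\newcommand\bc{\mathbf c}
\newcommand\di{\partial}
\newcommand\dist{\mathrm{dist}}
\newcommand\Flux{\mathrm{Flux}}
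\newcommand\Hess{\mathrm{Hess}}
\newcommand\supp{\mathrm{supp}\,}

\begin{document}

\begin{center}
{\bf\LARGE Proper complete minimal surfaces\\[2mm] in Riemannian manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{6mm}

\begin{quote}
{\small
\noindent{\bf Abstract}\ \ Let $X$ be a Riemannian manifold of dimension $n\ge3$ with an exhaustion function for which the second and third largest eigenvalues of the Hessian have positive sum. We show that conformal minimal immersions of a compact bordered Riemann surface $M$ into $X$ are locally uniform limits of proper complete conformal minimal immersions $\mathring M\to X$. This covers all mean-convex domains of $\R^n$ and all Hadamard manifolds. With no hypothesis on $X$, we obtain uniform approximation by complete minimal surfaces with Jordan boundary. In particular, there are complete minimal surfaces in an open hemisphere of $\mathbb S^3$, which answers a question of Choe. The main tool is an approximate solution of the Riemann--Hilbert problem for minimal surfaces in an arbitrary Riemannian manifold.

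\smallskip
\noindent{\bf Keywords}\ \ Minimal surface, bordered Riemann surface, Riemann--Hilbert problem, Calabi--Yau problem.

\smallskip
\noindent{\bf MSC (2020):}\ \ 53A10, 53C42; 58E20, 35Q15.}
\end{quote}

\section{Introduction}\label{sec:intro}

Which Riemannian manifolds contain complete proper minimal surfaces of a prescribed conformal type? For domains in Euclidean spaces much is known, thanks to the Weierstrass representation; see \cite[Chapters 7 and 8]{AFL}. In this paper we develop a method that needs no representation formula. It gives existence and approximation theorems for arbitrary metrics in all dimensions $n\ge3$; see Theorems \ref{th:main}, \ref{th:CY}, and \ref{th:boundary}.

Throughout, $X$ is a smooth connected Riemannian manifold of dimension $n\ge 3$. It need not be complete or orientable. For a smooth function $\rho$ on $X$, let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of its Riemannian Hessian $\Hess_\rho$. We call $X$ {\em partially minimally convex} if it has a smooth exhaustion function satisfying
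\begin{equation}\label{eq:P}
 \lambda_{n-2}+\lambda_{n-1}>0
\end{equation}
at every point. By the min-max principle, \eqref{eq:P} holds at $x$ if and only if every hyperplane of $T_xX$ contains a $2$-plane on which $\Hess_\rho$ has positive trace.

Here is our main result.

\begin{theorem}\label{th:main}
Let $X$ be a partially minimally convex Riemannian manifold of dimension $n\ge3$, let $M$ be a compact bordered Riemann surface, and let $F_0\colon M\to X$ be a conformal minimal immersion. Then $F_0$ is a limit, locally uniformly in $\mathring M=M\setminus bM$, of proper complete conformal minimal immersions $F\colon\mathring M\to X$. These can be chosen to be embeddings if $n\ge5$, and to satisfy $\Flux(F)=\Flux(F_0)$ if $X$ is a domain in the Euclidean space $\R^n$.
\end{theorem}

A {\em compact bordered Riemann surface} is understood to be connected, with smooth nonempty boundary $bM$, and its complex structure is never changed. A {\em conformal minimal immersion} is a conformal harmonic immersion; on $M$ we take it smooth up to the boundary. (In $\R^n$, those of class $\Cs^1(M)$ are limits of smooth ones with the same flux \cite[Chapter 3]{AFL}.) An immersion is {\em complete} if it induces a complete metric. For maps to $\R^n$, the {\em flux} assigns to a loop in $M$ the integral of $\Im\,\di F$ over it.

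When $n=3$, condition \eqref{eq:P} says that $\rho$ is strongly $2$-plurisubharmonic. Hence, for domains $X\subset\R^3$, Theorem \ref{th:main} is the theorem of Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c, and L\'opez on minimally convex domains \cite[Theorem 1.1]{ADFL19}. For $n>3$ the result was known for convex domains of $\R^n$ \cite{ADFL15} and, more generally, for $(n-2)$-convex ones; see \cite[Remark 3.8]{ADFL19}, \cite[Chapter 8]{AFL}, and the recent account in \cite{AF26}. (A domain is {\em $p$-convex} if it has an exhaustion function with $\lambda_1+\dots+\lambda_p>0$.) The case $p=n-1$ was left open in \cite[Remark 3.8]{ADFL19}, because the Riemann--Hilbert problem for nonflat minimal discs could be solved only in $\R^3$. The inequality $\lambda_1+\dots+\lambda_{n-1}>0$ implies \eqref{eq:P}, and mean-convex domains are $(n-1)$-convex (see \cite{HL} and \cite[Theorem 1.2]{ADFL19}). So we obtain the following.

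\begin{corollary}\label{cor:mean}
The conclusion of Theorem \ref{th:main} holds for every $(n-1)$-convex domain in $\R^n$, $n\ge3$. In particular, it holds for every domain, bounded or not, whose boundary is of class $\Cs^2$ and has nonnegative mean curvature.
\end{corollary}

\begin{example}\label{ex:examples}
The following manifolds of dimension at least three are also partially minimally convex.
\begin{itemize}
\item[(a)] Hadamard manifolds, such as hyperbolic spaces. Take the squared distance from a point.
\item[(b)] The open hemisphere $\{x_{n+1}>0\}$ of $\mathbb S^n$. The function $-\log x_{n+1}$ is strongly convex.
\item[(c)] Products $Y\times\R^2$ with $Y$ compact. Take the squared norm on $\R^2$.
\item[(d)] K\"ahler manifolds with an exhaustion function whose Levi form has at least two positive eigenvalues everywhere. Every real tangent hyperplane then contains a complex line on which the Hessian has positive trace.
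\end{itemize}
By (d), condition \eqref{eq:P} is a Riemannian counterpart of the hypothesis under which proper holomorphic curves were constructed in \cite{DF07}.
\qed\end{example}

Convexity is needed only for properness. Completeness can always be achieved.

\begin{theorem}\label{th:CY}
Let $X$ be any Riemannian manifold of dimension $n\ge3$ and $M$ a compact bordered Riemann surface. Every conformal minimal immersion $M\to X$ is a uniform limit on $M$ of continuous maps $F\colon M\to X$ such that $F|_{\mathring M}$ is a complete conformal minimal immersion and $F|_{bM}$ is injective. If $n\ge5$, then $F$ can be chosen injective on $M$.
\end{theorem}

This is known as the {\em Calabi--Yau property}. The first bounded complete minimal surface in $\R^3$ is due to Nadirashvili \cite{Nad}. Control of the conformal structure was obtained in \cite{AF15}, and Theorem \ref{th:CY} for $X=\R^n$ is \cite[Theorem 1.1]{ADFL15}. In curved spaces, such results were available for classes of surfaces that come from holomorphic curves, notably for superminimal surfaces in self-dual Einstein four-manifolds \cite{F21}.

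Every $M$ immerses holomorphically into the unit disc $\D$ by \cite{GN}. Composing with a small minimal disc (Lemma \ref{lem:discs}) gives conformal minimal immersions of $M$ into any open subset of $X$. Theorems \ref{th:main} and \ref{th:CY} therefore imply the following.

\begin{corollary}\label{cor:Choe}
For every compact bordered Riemann surface $M$, each nonempty open set in a Riemannian manifold of dimension at least three contains a complete conformal minimal immersion of $\mathring M$ with Jordan boundary. Moreover, $\mathring M$ admits a proper complete conformal minimal immersion into an open hemisphere of $\mathbb S^3$.
\end{corollary}

Choe \cite{Choe} asked whether a complete immersed minimal surface in $\mathbb S^3$ can miss a great sphere; see Bessa and Pessoa \cite{BP} for restrictions on such surfaces. Corollary \ref{cor:Choe} shows that it can.

Our third theorem gives continuity up to the boundary. For domains in $\R^3$, compare \cite[Theorem 1.9]{ADFL19}.

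\begin{theorem}\label{th:boundary}
Let $D\Subset X$ be a smoothly bounded domain. Assume that the principal curvatures $\kappa_1\le\dots\le\kappa_{n-1}$ of $bD$ with respect to the inner normal satisfy $\kappa_{n-2}+\kappa_{n-1}>0$ everywhere. Then there are $\delta,C>0$ with the following property. If $F_0\colon M\to D$ is a conformal minimal immersion of a compact bordered Riemann surface and
\[
 m:=\max_{\zeta\in bM}\dist(F_0(\zeta),bD)\le\delta,
\]
then $F_0$ is a limit, locally uniformly in $\mathring M$, of continuous maps $F\colon M\to\overline D$ such that $F(bM)\subset bD$, the map $F\colon\mathring M\to D$ is a proper complete conformal minimal immersion, and $\sup_M\dist(F,F_0)\le C\sqrt m$. If $D$ is partially minimally convex, the restriction $m\le\delta$ can be dropped. If $X=\R^n$, the flux can be preserved.
\end{theorem}

\begin{remark}\label{rem:sharp}
The curvature condition is sharp, apart from the case of equality. Suppose that $\kappa_{n-2}+\kappa_{n-1}<0$ at $x_0\in bD$, and let $d$ be the distance from $bD$ in $\overline D$. At $x_0$, the form $\Hess_d$ has positive trace on every $2$-plane tangent to $bD$. So, for large $k$, the Hessian of $e^{kd}$ has positive trace on all $2$-planes over a neighborhood $U$ of $x_0$ in $\overline D$, and $e^{kd}$ is subharmonic on minimal surfaces in $U$. By the maximum principle, no map $F$ as in Theorem \ref{th:boundary} has its image in $U$. Hence the conclusion fails for small discs $F_0$ near $x_0$. (For $\R^3$ this argument is in \cite[Remark 1.11]{ADFL19}.)
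\qed\end{remark}

The three theorems are proved in Section \ref{sec:proofs}. They rest on the Riemann--Hilbert theorem of Section \ref{sec:RH}. It says that if a minimal disc $\alpha(\zeta,\cdot)$ is centered at each boundary point $F(\zeta)$, then $F$ can be modified, essentially only near $bM$, so that its boundary follows the boundaries of the discs. Its proof has two parts. First we insert a boundary layer that winds about $2N$ times around the discs, and solve the equations in this layer to all orders in $N^{-1/2}$. Then we show that the linearized equations have a right inverse whose norm grows at most like a power of $N$. Although the curvature of the layer is large, it is dominated by the Laplacian of a function of size $\log N$, which serves as a Carleman weight. A contraction argument then gives an exact solution.

Several ideas come from earlier work. The leading term \eqref{eq:Theta} of the layer is modeled on the spinor formula used in $\R^3$ in \cite{AF15,ADFL15}. Lemma \ref{lem:L2} applies H\"ormander's method \cite{Hor}, and correcting a formal solution is a standard device in singular perturbation theory. The lifting scheme and the passage of critical points follow \cite[Section 3]{ADFL19} and \cite[Section 3.11]{F17}. Pythagoras' theorem is used to gain intrinsic distance as in \cite{Nad,ADFL15}.

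\section{Conformal minimal immersions and their deformations}\label{sec:prelim}

This section sets up the equations and their linearization, and provides the small minimal discs and the general position lemma used later.

\subsection{The equations}
Each component of $bM$ has a collar with a holomorphic coordinate $z=s+it$, where $-s_0\le s\le0$, $t\in\R/2\pi\Z$, and $bM=\{s=0\}$. Prolonging the collars up to $s=a$ gives a surface $M_a$; we put $M'=M_1$. Fix a conformal metric on $M'$ that equals $|dz|^2$ on the collars. The Laplacian $\Delta$, integrals, and norms of tensors refer to this metric, and $\|\cdot\|_{k,K}$ is the $\Cs^k$ norm on $K$. We also fix a H\"older exponent $\gamma\in(0,1)$.

By Nash's theorem \cite{Nash} we may assume that $X$ is a Riemannian submanifold of some $\R^\ell$. Let $\pi$ be the normal retraction of a tubular neighborhood onto $X$, and let $P(x)$ be the orthogonal projection onto $T_{\pi(x)}X$. A dot denotes the complex bilinear extension of the inner product. For a map $u$ from a domain in $M'$ to $X$ we set, in local holomorphic coordinates,
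\[
 T(u)=P(u)u_{z\bar z},\qquad Q(u)=u_z\cdot u_z .
\]
These are tensors: the tension field and the Hopf differential. An immersion $u$ is conformal minimal precisely when $T(u)=0$ and $Q(u)=0$. We always have
\begin{equation}\label{eq:Bianchi}
 Q(u)_{\bar z}=2\,T(u)\cdot u_z .
\end{equation}

Let $u$ be any smooth immersion, and let $\Pi=\Pi_u$ be the orthogonal projection of $\R^\ell$ onto its normal space in $TX$. For small sections $v$ of $u^*TX$ put
\begin{equation}\label{eq:Phi}
 \Phi(v)=\bigl(\Pi\, T(G),\,Q(G)\bigr),\qquad G=\pi(u+v).
\end{equation}
This is a smooth map from a ball in $\Cs^{2,\gamma}$ to $\Cs^{0,\gamma}\times\Cs^{1,\gamma}$.

\begin{remark}\label{rem:Phi}
Suppose that $\Phi(v)=0$ and that $G$ is an immersion with $|\Pi_G-\Pi|<1$ in operator norm. By \eqref{eq:Bianchi}, $T(G)$ is normal to $G$, so $\Pi T(G)=0$ forces $T(G)=0$. Thus $G$ is a conformal minimal immersion. It is smooth in the interior by elliptic regularity.
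\qed\end{remark}

\subsection{The linearized equations}
The linearizations of $T$ and $Q$ at $u$ are
\[
 Jv=P(u)v_{z\bar z}+dP_u(v)u_{z\bar z},\qquad \dot Qv=2u_z\cdot v_z .
\]
Put $E=u_z\cdot u_{\bar z}$ and $A=\Pi u_{zz}$. Write $v=\nu+yu_z+\bar yu_{\bar z}$ with $\nu=\Pi v$, and define
\begin{gather*}
 \Lc\nu=\Pi J\nu+2E^{-1}\Re\bigl((\nu\cdot\bar A)A\bigr),\\
 \Lambda v=\bigl(\Lc\nu+E^{-1}\Re(\bar qA),\ q\bigr),\quad\text{where}\quad q=2E\,\overline{y_{\bar z}}-2\nu\cdot A .
\end{gather*}
We have $\dot Q\nu=-2\nu\cdot A$. For $v^\top=yu_z+\bar yu_{\bar z}$, differentiation gives
\begin{align*}
 \Pi Jv^\top&=2\Re\bigl(y_{\bar z}A+y_z\Pi T+y\,\Pi T_z\bigr),\\
 \dot Qv^\top&=2E\,\overline{y_{\bar z}}+2y_zQ+yQ_z+\bar yQ_{\bar z},
\end{align*}
where $T=T(u)$ and $Q=Q(u)$. Since $d\Phi(0)=(\Pi J,\dot Q)$, it follows that
\begin{equation}\label{eq:difference}
 d\Phi(0)v-\Lambda v=\bigl(2\Re(y_z\Pi T+y\,\Pi T_z),\ 2y_zQ+yQ_z+\bar yQ_{\bar z}\bigr).
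\end{equation}
In particular, $d\Phi(0)=\Lambda$ when $u$ is conformal minimal. The equation $\Lambda v=(f,q)$ is the triangular system
\begin{equation}\label{eq:triangular}
 \Lc\nu=f-E^{-1}\Re(\bar qA),\qquad \overline{y_{\bar z}}=\frac{q+2\nu\cdot A}{2E}.
\end{equation}

The normal connection $\nabla=\Pi d$ has curvature $O(|d\Pi|^2)$. For a real coordinate derivative $\di_j$ we have $\Pi\di_j^2\nu=\nabla_j^2\nu-(\di_j\Pi)^2\nu$. Also $A=-\Pi_zu_z$, so $|A|^2\le C|d\Pi|^2E$. Hence, with $\Delta^\perp$ the Laplacian of $\nabla$,
\begin{equation}\label{eq:L}
 \Lc=\tfrac14\Delta^\perp+B,\qquad |B|\le C\bigl(|d\Pi|^2+|\Delta u|\bigr).
\end{equation}
Here $B$ is an endomorphism of the normal bundle, and $C$ is uniform for maps into a fixed compact subset of $X$.

\begin{lemma}\label{lem:L2}
Let $S\subset M'$ be a compact domain and $u$ a smooth immersion of $S$ into a compact set $X_0\subset X$. Suppose that smooth functions $W\ge1/2$ and $\varphi$ on $S$ satisfy
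\begin{equation}\label{eq:weights}
 |d\Pi|^2+|\Delta u|\le C_0W,\qquad \Delta\log W\ge-C_0W,\qquad \Delta\varphi\ge W .
\end{equation}
Then there is a linear map $f\mapsto\nu$ on square integrable normal fields such that $\Lc\nu=f$ in $\mathring S$ and
\[
 \int_S|\nu|^2e^{-\varkappa\varphi}\le C\int_S|f|^2e^{-\varkappa\varphi}.
\]
The constants $\varkappa,C>0$ depend only on $C_0$, $X_0$, and $M'$.
\end{lemma}

\begin{proof}
Let $\nabla=\nabla'+\nabla''$ be a unitary connection with curvature $\Omega$ on a Hermitian bundle over $S$, split by type. For a section $\psi$ with compact support in $\mathring S$ and a smooth weight $\phi$,
\begin{equation}\label{eq:Bochner}
 \min\Bigl\{\int|\nabla'\psi|^2e^{\phi},\int|\nabla''\psi|^2e^{\phi}\Bigr\}\ge c\int(\Delta\phi-C|\Omega|)\,|\psi|^2e^{\phi},
\end{equation}
with absolute constants $c,C>0$. This is the Bochner--Kodaira inequality. In a flat coordinate it follows from $[Y^*,Y]=\phi_{z\bar z}-[\nabla_z,\nabla_{\bar z}]$ for $Y=e^{\phi/2}\nabla_{\bar z}e^{-\phi/2}$, and from the same identity with $z$ and $\bar z$ exchanged.

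Let $\psi$ be a compactly supported normal field. Apply \eqref{eq:Bochner} to $\nabla'\psi$ with weight $\varkappa\varphi$, and then to $\psi$ with weight $\varkappa\varphi+\log W$. In both cases the curvature is $O(W)$. For large $\varkappa$ we get
\[
 \int|\nabla''\nabla'\psi|^2e^{\varkappa\varphi}\ge c_1\varkappa\int|\nabla'\psi|^2We^{\varkappa\varphi}\ge c_2\varkappa^2\int|\psi|^2W^2e^{\varkappa\varphi}.
\]
By \eqref{eq:L}, the formal adjoint $\Lc^*$ differs from a constant multiple of $\nabla''\nabla'$ by an endomorphism of size $O(W)$. This term is absorbed when $\varkappa$ is large, so $\int|\psi|^2e^{\varkappa\varphi}\le C\int|\Lc^*\psi|^2e^{\varkappa\varphi}$. The Riesz representation theorem, applied to the functional $\Lc^*\psi\mapsto\int f\cdot\psi$ on the closure of the range of $\Lc^*$, gives $\nu$.
\end{proof}

\subsection{Small minimal discs}
Let $\Jc\to X$ be the bundle of triples $j=(x,\theta,\omega)$, where $\theta=(e_1-ie_2)/2$ for an orthonormal pair $e_1,e_2\in T_xX$, and $\omega\in T_xX\otimes\C$ is orthogonal to $e_1$ and $e_2$. Its fibers are connected because $n\ge3$.

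\begin{lemma}\label{lem:discs}
There are a continuous function $r_*>0$ on $\Jc$ and a smooth family of conformal minimal immersions $\alpha_{j,r}\colon\cD\to X$, for $j\in\Jc$ and $0<r<r_*(j)$, of the form
\[
 \alpha_{j,r}(\xi)=\exp_x\bigl(2\Re(r\theta\xi+r^2\omega\xi^2)+v_{j,r}(\xi)\bigr).
\]
Here $v_{j,r}(0)=0$, $dv_{j,r}(0)=0$, and $\|v_{j,r}\|_{2,\cD}=O(r^3)$ locally uniformly in $j$.
\end{lemma}

\begin{proof}
Pull the metric of $X$ back by $\exp_x(r\,\cdot)$ and divide it by $r^2$. The resulting metric $g_r$ depends smoothly on $r$ up to $r=0$. It agrees with the flat metric $g_0$ at the origin, and $g_r-g_0=O(r^2)$ with all derivatives on bounded sets. Consider the maps $2\Re(\theta\xi+r\omega\xi^2)+v(\xi)$, where $v\in\Cs^{2,\gamma}(2\cD,T_xX)$ has vanishing $1$-jet at $0$. We require the vanishing of the Hopf differential for $g_r$, which is automatic at $0$, and of the component of the $g_r$-tension that is $g_0$-orthogonal to $e_1,e_2$.

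For $v=0$ both quantities are $O(r^2)$, since $\theta\cdot\theta=\theta\cdot\omega=0$. At $r=0$, $v=0$, their linearization is $v\mapsto(\nu_{\xi\bar\xi},\overline{y_{\bar\xi}})$. It has a right inverse on pairs $(f,q)$ with $q(0)=0$: solve the Dirichlet problem for $\nu$, take the Cauchy transform for $y$, and subtract the $1$-jets at $0$. This involves no choice of normal frame. The implicit function theorem gives a unique small solution $v=O(r^2)$ in the range of this right inverse, smooth in $(j,r)$. As in Remark \ref{rem:Phi}, we obtain conformal minimal immersions, and they are jointly smooth on $\cD$ by interior regularity. Take $v_{j,r}=rv$.
\end{proof}

\begin{remark}\label{rem:generic}
If $F\colon M\to X$ is a conformal immersion, a generic section of $F^*\Jc$ over $bM$ satisfies $F_z\cdot\theta\ne0$ everywhere. Indeed, the lines $\C\theta$ form an irreducible quadric in $\C\mathbb P^{n-1}$. The equation $F_z\cdot\theta=0$ cuts out a proper complex subvariety of it, which has real codimension two, whereas $\dim bM=1$.
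\qed\end{remark}

\subsection{General position}
In $\R^n$ the next lemma is known, and there the flux can be preserved as well; see \cite[Section 4]{ADFL15} and \cite[Chapter 3]{AFL}.

\begin{lemma}\label{lem:gp}
A conformal minimal immersion $F$ from a neighborhood of $M$ in $M'$ to $X$ is a $\Cs^1(M)$ limit of conformal minimal immersions that are injective on $bM$, and on $M$ if $n\ge5$.
\end{lemma}

\begin{proof}
Let $F$ be defined on $M_{2a}$, $a>0$, and consider \eqref{eq:Phi} on $M_a$ with $u=F$. Lemma \ref{lem:L2} applies on $M_{2a}$ with $W=1$ and $\varphi=\varphi_0$, where $\Delta\varphi_0=1$. We extend the data to $M_{2a}$ and solve \eqref{eq:triangular} by this lemma, interior Schauder estimates, and a Cauchy--Green operator. This gives a bounded right inverse of $d\Phi(0)=\Lambda$. So, near $0$, the set $\Phi^{-1}(0)$ is a Banach manifold with tangent space $\ker\Lambda$, and its points give conformal minimal immersions that are smooth on $M$.

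We claim that elements of $\ker\Lambda$ take arbitrary values at two given points $p\ne p'$ of $M$. The tangential values can be adjusted by holomorphic vector fields, so only solutions of $\Lc\nu=0$ need to be considered. By local solvability there is a solution $\nu_0$ near $\{p,p'\}$ with the required values. Let $\chi$ be a cut-off function supported there and equal to $1$ near $p,p'$. Choose a holomorphic function $g$ on $M'$ with $g(p)=g(p')=0$ and $|g|>1$ on $\supp d\chi$. Solve $\Lc\nu_k=\Lc(\chi\nu_0)$ by Lemma \ref{lem:L2} with $\varphi=\varphi_0+k(|g|^2-1)$. As $k\to\infty$, the estimate shows that $\nu_k\to0$ near $p,p'$ in $L^2$, and hence pointwise, since $\Lc\nu_k=0$ there. The solutions $\chi\nu_0-\nu_k$ show that the attainable pairs of values form a dense linear subspace. This proves the claim.

Maps that are $\Cs^1$ close to $F$ separate all pairs of distinct points in a fixed neighborhood of the diagonal. By the claim and compactness, there is a finite dimensional family $G_b$ of conformal minimal immersions through $F$ such that $b\mapsto(G_b(p),G_b(p'))$ is a submersion for all remaining pairs. The solutions $(b,p,p')$ of $G_b(p)=G_b(p')$ then form a submanifold of codimension $n$. Its projection to the parameter space has measure zero if $p,p'$ range over $bM$, or if they range over $M$ and $n\ge5$.
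\end{proof}

\section{The Riemann--Hilbert problem in a Riemannian manifold}\label{sec:RH}

This section is devoted to the following theorem. For $X=\R^3$, compare \cite[Theorem 3.2]{ADFL19}; for flat discs in parallel planes of $\R^n$, see \cite[Theorem 3.6]{ADFL15}. We write $\dist_F$ for the distance induced on $M$ by an immersion $F$. A map to $\R^n$ is {\em nonflat} if its image lies in no affine $2$-plane.

\begin{theorem}\label{th:RH}
Let $F\colon M\to X$ be a conformal minimal immersion. Let $\alpha\colon bM\times\cD\to X$ be a smooth map such that, for every $\zeta\in bM$, the map $\xi\mapsto\alpha(\zeta,\xi)$ is a conformal minimal immersion with
\begin{equation}\label{eq:transverse}
 \alpha(\zeta,0)=F(\zeta),\qquad F_z(\zeta)\cdot\alpha_\xi(\zeta,0)\ne0 .
\end{equation}
Let $r_\alpha>0$ be such that these discs induce metrics $\ge r_\alpha^2|d\xi|^2$. Given $\epsilon>0$, a compact set $K\subset\mathring M$, and $p_0\in\mathring M$, there is a conformal minimal immersion $G$ from a neighborhood of $M$ in $M'$ to $X$ such that:
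\begin{itemize}
\item[\rm(i)] $\dist(G(\zeta),\alpha(\zeta,b\D))<\epsilon$ for all $\zeta\in bM$;
\item[\rm(ii)] for each $p\in M$, either $|G(p)-F(p)|<\epsilon$, or $\dist(G(p),\alpha(\zeta,\cD))<\epsilon$ for some $\zeta\in bM$ within distance $\epsilon$ of $p$;
\item[\rm(iii)] $\|G-F\|_{1,K}<\epsilon$;
\item[\rm(iv)] $\dist_G(p_0,bM)>\dist_F(p_0,bM)+r_\alpha-\epsilon$;
\item[\rm(v)] $\Flux(G)=\Flux(F)$ if $X$ is a domain in $\R^n$ and $F$ is nonflat.
\end{itemize}
\end{theorem}

\subsection{The boundary layer}
We work in one collar at a time and write $\alpha(t,\xi)$ for $\alpha(it,\xi)$. For a large integer $N$ we shall substitute
\begin{equation}\label{eq:scaling}
 h=N^{-1/2},\qquad w=Nz,\qquad \sigma=\Re w,\qquad \eta=e^w .
\end{equation}
For now, $h$ is a formal parameter, and $t\in\R/2\pi\Z$ and $w\in\C/2\pi i\Z$, with $\sigma\le0$, are independent variables. On functions of $(t,w)$, the operator $h^2\di_z$ becomes
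\[
 \Dc=\di_w-\tfrac i2h^2\di_t .
\]
The model for the layer is $U_0(t,w)=\alpha(t,\eta^2)$. For each $t$ it is a conformal minimal immersion of the half-cylinder $\sigma\le0$.

Put $\ba(t)=F_z(it)$ and $\bc(t)=2\alpha_\xi(t,0)$. Then $\ba\cdot\ba=\bc\cdot\bc=0$ and $\ba\cdot\bc\ne0$. We need a smooth periodic field $\bb(t)\in T_{F(it)}X\otimes\C$ with
\[
 \bb\cdot\ba=\bb\cdot\bc=0,\qquad \bb\cdot\bb=-2\,\ba\cdot\bc .
\]
For each $t$ the solutions form a nonsingular affine quadric in $\C^{n-2}$. If $n\ge4$, this quadric is connected, so $\bb$ exists. If $n=3$, the solutions form a double cover of the circle. Should this cover be nontrivial, we replace $\alpha(t,\xi)$ by $\alpha(t,e^{it}\xi)$. This multiplies $\bc$ by $e^{it}$, makes the cover trivial, and does not affect the theorem.

The Gram matrix of $\ba,\bb,\bc$ is invertible, so these vectors are linearly independent. By the choice of $\bb$,
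\begin{equation}\label{eq:Theta}
 \Theta:=h^2\ba+h\bb\eta+\bc\eta^2\quad\text{satisfies}\quad\Theta\cdot\Theta=0 .
\end{equation}

For $m\in\Z$, let $\Ec_m$ be the Fr\'echet space of smooth functions of $(t,w)$, scalar or vector valued, all of whose derivatives (including that of order zero) are $O(e^{\mu\sigma})$ for every $\mu<m$. Thus $\Ec_m\Ec_k\subset\Ec_{m+k}$. In the next lemma, $J$, $\dot Q$, $\Lc$, $\Pi$, $E$, and $A$ are those of $U_0(t,\cdot)$ in the coordinate $w$. Note that $\di_wU_0\in\Ec_2$, $A\in\Ec_4$, and $E^{-1}\in\Ec_{-4}$.

\begin{lemma}\label{lem:model}
Let $m\in\Z$.
\begin{itemize}
\item[\rm(a)] The operator $\di_{\bar w}$ maps $\Ec_m$ onto itself, and $\Lc$ maps the space of normal fields in $\Ec_m$ onto itself.
\item[\rm(b)] If $q\in\Ec_m$ and $q_{\bar w}\in\Ec_{m+1}$, then $q-g(t)\eta^m\in\Ec_{m+1}$ for some smooth function $g$.
\item[\rm(c)] Let $f\in\Ec_m$ be a section of $U_0^*TX$, and let $q\in\Ec_{m+2}$ satisfy $q_{\bar w}=2f\cdot\di_wU_0$. Then $Jv=f$ and $\dot Qv=q$ for some section $v\in\Ec_m$ of $U_0^*TX$.
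\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $H^k_\mu=e^{\mu\sigma}H^k$ be the weighted Sobolev spaces on the whole cylinder, with $m-1<\mu<m$. Since $\mu\notin\Z$, the Fourier transform shows that $\di_{\bar w}\colon H^{k+1}_\mu\to H^k_\mu$ and $\Delta_w\colon H^{k+2}_\mu\to H^k_\mu$ are isomorphisms, and that the inverses for two such weights agree on their common domain. Extend the right-hand side smoothly so that it vanishes for $\sigma\ge1$. It is then a smooth function of $t$ with values in every $H^k_\mu$. With Sobolev's embedding theorem, this settles the case of $\di_{\bar w}$.

The operator $\Lc$ involves no derivatives in $t$, so by a partition of unity it suffices to work near one value $t_0$. In an orthonormal normal frame of $\alpha(t,\cdot)$ that is smooth on $\cD$, we have $4\Lc=\Delta_w+B_t$, where $B_t$ is a first order operator with coefficients in $\Ec_2$. Extend the coefficients so that they vanish for $\sigma\ge1$, and fix $\mu$. Then $B_t\colon H^2_\mu\to H^0_\mu$ is compact, so $\Delta_w+B_t$ is Fredholm.

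The annihilator of its range consists of solutions of the adjoint equation. By unique continuation for the inequality $|\Delta\psi|\le C(|\psi|+|d\psi|)$ (see \cite{Aro}), no nonzero solution vanishes on $\{0<\sigma<1\}$. Hence, for $t=t_0$, the range has a finite dimensional complement consisting of smooth functions $g$ supported in $\{0<\sigma<1\}$. The map $(\nu,g)\mapsto(\Delta_w+B_t)\nu+g$ is thus surjective for $t$ near $t_0$, with a right inverse that is smooth in $t$. This solves the equation on $\{\sigma\le0\}$, with $\nu$ smooth in $t$ with values in $H^2_\mu$. Finally, $B_t$ maps $H^{k+1}_\mu$ to $H^k_{\mu'}$ for every $\mu'\in(m-1,m)$. Inverting $\Delta_w$ repeatedly, we see that $\nu$ is smooth in $t$ with values in every $H^k_{\mu'}$. So $\nu\in\Ec_m$.

(b) By (a), we can subtract an element of $\Ec_{m+1}$ to make $q$ holomorphic in $0<|\eta|<1$. Now use its Laurent series.

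(c) Solve \eqref{eq:triangular} with data $(\Pi f,q)$ by (a). We get $\nu\in\Ec_m$ and $y\in\Ec_{m-2}$, so $v\in\Ec_m$. By \eqref{eq:difference}, $\Pi Jv=\Pi f$ and $\dot Qv=q$. The field $Jv$ is tangent to $X$ because $T(U_0)=0$. Linearizing \eqref{eq:Bianchi} gives $2Jv\cdot\di_wU_0=q_{\bar w}=2f\cdot\di_wU_0$. Hence $Jv=f$.
\end{proof}

\subsection{A formal solution}
Let $\Rc=\Ec_0[[h]]$, and for $m\ge1$ put
\[
 \Fc_m=\Bigl\{\sum_{j\ge0}h^jf_j:\ f_j\in\Ec_{\max\{1,\,m-j\}}\Bigr\}.
\]
These are $\Rc$-modules, invariant under $\Dc$ and $\overline\Dc$, with $\Fc_m\Fc_k\subset\Fc_{m+k}$ and $h\Fc_m\subset\Fc_{m+1}$. Let $\widehat F\in\Rc$ be the Taylor series in $h$ of $F(h^2\sigma+it)$. Its coefficients are polynomials in $\sigma$. Smooth functions are applied to formal series by Taylor expansion about the constant term.

We call a real series $U=\widehat F+\sum_{j\ge0}h^jV_j$ {\em adapted} if $\pi(U)=U$ and
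\[
 V_0=U_0-F(it),\qquad V_1-2\Re(\bb\eta)\in\Ec_2,\qquad V_j\in\Ec_1\ \text{ for all } j .
\]
For such a series put $T(U)=P(U)\overline\Dc\Dc U$ and $Q(U)=\Dc U\cdot\Dc U$.

\begin{proposition}\label{prop:formal}
There is an adapted series $U$ with $T(U)=0$ and $Q(U)=0$.
\end{proposition}

\begin{proof}
If $U\in\widehat F+\Fc_2$ has constant term $U_0$ and $\Psi$ is smooth, then $\Psi(U)-\Psi(\widehat F)\in\Fc_2$. Indeed, the derivatives of $\Psi$ at $U_0$ and at $F(it)$ differ by elements of $\Ec_2$. It follows that $\pi\bigl(\widehat F+V_0+2h\Re(\bb\eta)\bigr)$ is adapted.

Since $\widehat F$ solves the equations and $\Dc\widehat F\in h^2\ba+h^4\Rc$, every adapted $U$ satisfies
\begin{gather}
 \Dc U\in h^2\Rc+\Fc_2,\qquad \Dc U-\Theta\in\Fc_3+h^4\Rc,\label{eq:DU}\\
 T(U)\in\Fc_2,\qquad Q(U)\in\Fc_4,\qquad \overline\Dc Q(U)=2\,T(U)\cdot\Dc U.\label{eq:TQ}
\end{gather}
Also $P(U)T(U)=T(U)$, so the first nonzero coefficient of $T(U)$ is a section of $U_0^*TX$. We shall arrange, by induction on $k\ge1$, that
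\begin{equation}\label{eq:stage}
 T(U)\in h^k\Fc_2,\qquad Q(U)\in h^k\Fc_4 .
\end{equation}

Every adapted series satisfies \eqref{eq:stage} for $k=1$. Indeed, the constant terms of $T(U)$ and $Q(U)$ vanish because $U_0$ is conformal minimal. The coefficient of $h$ in $T(U)$ is $JV_1$, which lies in $\Ec_2$ because $\Re(\bb\eta)$ is harmonic in $w$. By \eqref{eq:Theta} and \eqref{eq:DU}, $Q(U)\in\Fc_5+h^4\Rc$, so the coefficients of $h,h^2,h^3$ in $Q(U)$ lie in $\Ec_4,\Ec_3,\Ec_2$, respectively. All remaining coefficients lie in $\Ec_1$ by \eqref{eq:TQ}.

Assume \eqref{eq:stage}. Let $Y\in\Fc_2$ be a series whose coefficients are sections of $U_0^*TX$, and put $U'=\pi(U+h^kY)$. As $2k\ge k+1$, Taylor's formula and \eqref{eq:DU} give
\begin{equation}\label{eq:change}
\begin{aligned}
 U'-U&\equiv h^kY &&\bmod h^{k+1}\Fc_2,\\
 T(U')-T(U)&\equiv h^kJY&&\bmod h^{k+1}\Fc_2,\\
 Q(U')-Q(U)&\equiv 2h^k\,\Dc U\cdot\Dc Y&&\bmod h^{k+1}\Fc_4 .
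\end{aligned}
\end{equation}
So $U'$ is adapted and still satisfies \eqref{eq:stage}. We make three such changes. Before each one, we write the current errors as $T(U)=h^k\sum h^jf_j$ and $Q(U)=h^k\sum h^jq_j$.

{\em Step 1.} We have $f_0\in\Ec_2$ and $q_0\in\Ec_4$, and \eqref{eq:TQ} gives $\di_{\bar w}q_0=2f_0\cdot\di_wU_0$. Lemma \ref{lem:model}(c) with $m=2$ provides $Y\in\Ec_2$ that makes $f_0=0$ and $q_0=0$.

{\em Step 2.} Now $f_1\in\Ec_1$ and $q_1\in\Ec_3$ satisfy the same relation. Lemma \ref{lem:model}(c) with $m=1$ gives $v\in\Ec_1$ with $Jv=-f_1$ and $\dot Qv=-q_1$. After the change with $Y=hv$ we have
\[
 T(U)\in h^{k+1}\Fc_2,\qquad Q(U)\equiv h^k(h^2q_2+h^3q_3)\ \bmod h^{k+1}\Fc_4,
\]
where $q_2\in\Ec_2$ and $q_3\in\Ec_1$.

{\em Step 3.} By \eqref{eq:DU} and \eqref{eq:TQ}, we now have $\overline\Dc Q(U)\in h^{k+1}\Fc_4$. Hence $\di_{\bar w}q_2\in\Ec_3$ and $\di_{\bar w}q_3\in\Ec_2$. By Lemma \ref{lem:model}(b),
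\[
 Q(U)\equiv h^k\bigl(h^2g_2(t)\eta^2+h^3g_1(t)\eta\bigr)\ \bmod h^{k+1}\Fc_4 .
\]
Let $\beta(t)$ be the vector in the span of $\ba,\bb,\bc$ with
\[
 2\beta\cdot\ba=-g_1,\qquad 2\beta\cdot\bb=-g_2,\qquad\beta\cdot\bc=0,
\]
and take $Y=2hP(U_0)\Re(\beta\eta)$. Modulo $h\Fc_2$ we have $JY\equiv0$ and $\Dc Y\equiv h\beta\eta$. By \eqref{eq:DU}, $2\Dc U\cdot\Dc Y\equiv2h\eta\,\Theta\cdot\beta$ modulo $h\Fc_4$, and this cancels the remaining error. So \eqref{eq:stage} holds with $k+1$ in place of $k$.

The $k$-th stage does not alter the coefficients of $h^j$ for $j<k$. Thus each coefficient eventually stabilizes, and the limit series proves the proposition.
\end{proof}

\subsection{An approximate solution}
A function or tensor depending on $N$ is called {\em negligible} if each of its $\Cs^k$ norms is $O(N^{-j})$ for all $j$. It is called {\em moderate} if each of its $\Cs^k$ norms is bounded by some power of $N$. From now on $N$ is large, and constants do not depend on it.

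Let $U=\widehat F+\sum h^jV_j$ be given by Proposition \ref{prop:formal}. By Borel's lemma in the Fr\'echet space $\Ec_1$, there is a smooth curve $h\mapsto V^h\in\Ec_1$ with Taylor series $\sum h^jV_j$ at $0$. Let $\chi(s)\in[0,1]$ be a smooth function that vanishes near $s=-s_0$ and equals $1$ for $s\ge-s_0/2$. With the substitution \eqref{eq:scaling}, define
\begin{equation}\label{eq:u}
 u(z)=\pi\bigl(F(z)+\chi(s)V^h(t,Nz)\bigr)
\end{equation}
on each collar, and $u=F$ elsewhere. We refer to the set $-(\log N)^2\le\sigma\le0$ as {\em the layer}. Off the layer, $\chi V^h$ is negligible. On the layer, $F+V^h=U_0+o(1)$ uniformly. Hence $u\colon M\to X$ is well defined and has values in a fixed compact set.

Our Carleman weight is
\[
 \varphi=\varphi_0+\chi(s)\bigl(e^{\sigma}+\log(1+Ne^{2\sigma})\bigr),\qquad W=\Delta\varphi,
\]
where $\Delta\varphi_0=1$ on $M'$ and the second term is added on every collar.

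\begin{lemma}\label{lem:approx}
For some constant $\sigma_1>0$, the map $u$ extends to an immersion of $S=M_{\sigma_1/N}$ into a fixed compact subset of $X$ such that:
\begin{itemize}
\item[\rm(a)] $T(u)$ and $Q(u)$ are negligible on $S^+=M_{2/N^2}$;
\item[\rm(b)] $u$, $\Pi$, and the inverse of the induced metric are moderate on $S$;
\item[\rm(c)] on $S$ we have $W\ge1/2$ and $|\varphi|\le\log N+C$, and \eqref{eq:weights} holds with $C_0$ independent of $N$.
\end{itemize}
\end{lemma}

\begin{proof}
Where $\chi=1$ we have $W=W_1+W_2+W_3$, with
\[
 W_1=1,\qquad W_2=N^2|\eta|,\qquad W_3=\frac{4N^2h^2|\eta|^2}{(h^2+|\eta|^2)^2}=\frac{N^2}{\cosh^2(\sigma-\log h)} .
\]
Elsewhere $W-1$ is negligible. The functions $\log W_1$ and $\log W_2$ are harmonic, and $\Delta\log W_3=-2W_3$. The inequality $W\Delta\log W\ge\sum W_i\Delta\log W_i$ then gives $\Delta\log W\ge-2W$. The bound on $\varphi$ is clear. Of (c), it remains to prove the first inequality in \eqref{eq:weights}.

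On the part of $M$ off the layer, $u-F$ is negligible and all the assertions hold. On the layer, the coefficients of $U$ and their derivatives are bounded by powers of $\log N$. Moreover, $F+V^h$ differs from the truncation of $U$ at order $k$ by $O(h^k)$, with all derivatives in $(t,w)$. Passing to derivatives in $z$ costs only powers of $N$. Since $k$ is arbitrary, Taylor's formula and the formal identities $\pi(U)=U$, $T(U)=0$, $Q(U)=0$ show that $u-F-V^h$, $T(u)$, and $Q(u)$ are negligible on the layer. Clearly $u$ is moderate.

Next we estimate the tangent planes on the layer. Put $Z=h^2u_z=\Theta+R$ and $\varrho=h+|\eta|$. Up to a negligible term,
\[
 R=h^2\bigl(F_z(z)-F_z(it)\bigr)+R_0+hR_1+h^2R_2,
\]
where $R_0\in\Ec_4$, $R_1\in\Ec_2$, and $R_2$ is bounded in $\Ec_1$ as $h\to0$. Writing $d'=h^2d$, we obtain
\begin{equation}\label{eq:R}
 |R|\le C\varrho^2\bigl(|s|+|\eta|^{1/2}+h^2\bigr),\qquad |d'R|\le C\varrho^2\bigl(|\eta|^{1/2}+h^2\bigr).
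\end{equation}
Since $\ba,\bb,\bc$ are linearly independent, $|\Theta|$ is comparable to $\varrho^2$. As $s\to0$ on the layer, \eqref{eq:R} shows that the same holds for $|Z|$ where $|\eta|$ is less than a small constant. It also holds on the rest of the layer, because there $Z=\di_wU_0+O(h)$. Since $Z\cdot Z$ is negligible, $u$ is an immersion whose induced metric is comparable to $N^2\varrho^4|dz|^2\ge|dz|^2$. This gives (b) on $M$, and also $|du|^2\le CW$.

The term of order $\eta^4$ in $\Theta\wedge\di_w\Theta$ vanishes. Hence
\[
 |d'\Theta|\le C(\varrho|\eta|+h^2\varrho^2),\qquad |\Theta\wedge d'\Theta|\le C(h|\eta|\varrho^2+h^2\varrho^4).
\]
We combine these bounds with \eqref{eq:R} and with $|s||\eta|/\varrho\le h|\sigma|e^\sigma\le C|\eta|^{1/2}$ to get
\[
 \frac{|Z\wedge dZ|}{|Z|^2}\le CN\Bigl(\frac{h|\eta|}{\varrho^2}+|\eta|^{1/2}+h^2\Bigr)\le C\sqrt W .
\]
The left side is the length of the differential of the map $[Z]$ to $\C\mathbb P^{\ell-1}$. The projection onto the tangent plane of $u$ is a smooth function of $[Z]$ near the quadric $Z\cdot Z=0$, and it equals $P(u)-\Pi$. Thus $|d\Pi|^2\le CW$. Also $|\Delta u|\le4|T(u)|+C|du|^2\le CW$. This proves (c) on $M$.

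Finally, on $-1\le\sigma\le0$ the map $u$, viewed as a function of $Nz$, has uniformly bounded derivatives of each order and uniformly injective differential. Extend it across $\sigma=0$ by a linear operator that is bounded in every $\Cs^k$ norm \cite{See}, and compose with $\pi$. The same bounds then hold for $\sigma\le\sigma_1$, with a fixed $\sigma_1>0$. Since $W\ge N^2$ for $\sigma\ge0$, properties (b) and (c) persist. Property (a) follows from Taylor's formula at $\sigma=0$, because $\sigma\le2/N$ on $S^+$.
\end{proof}

\subsection{The exact solution}

\begin{proof}[Proof of Theorem \ref{th:RH}]
Let $u$ be as in Lemma \ref{lem:approx}. Given $(f,q)\in\Cs^{0,\gamma}\times\Cs^{1,\gamma}$ on $S$ with support in $S^+$, solve the first equation of \eqref{eq:triangular} on $S$ by Lemma \ref{lem:L2}. As $|\varphi|\le\log N+C$, the unweighted $L^2$ norm of the solution operator is bounded by a power of $N$. Differentiating $\nu=\Pi\nu$ twice shows that $\nu$, as a map to $\R^\ell$, satisfies a system with principal part $\Delta$ and moderate coefficients. Interior Schauder estimates on discs whose radius is a fixed negative power of $N$ then bound $\nu$ in $\Cs^{2,\gamma}(M_{\sigma_1/(2N)})$, with the loss of a further power of $N$.

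Multiply the right side of the second equation of \eqref{eq:triangular} by a moderate cut-off function that is supported in $M_{\sigma_1/(2N)}$ and equals $1$ on $S^+$. Then solve for $y$ with a fixed Cauchy--Green operator on $M'$. Altogether, we obtain a linear operator $\Gamma$ and an exponent $k_0$ such that
\[
 \Lambda\Gamma(f,q)=(f,q)\ \text{ on }S^+,\qquad \|\Gamma(f,q)\|_{\Cs^{2,\gamma}(S^+)}\le N^{k_0}\|(f,q)\| .
\]

Let $\vartheta$ be a moderate cut-off function with support in the interior of $S^+$ and equal to $1$ on $M_{1/N^2}$. On sections of $u^*TX$ of class $\Cs^{2,\gamma}(S^+)$, consider the map
\[
 \mathcal K(v)=\Gamma\bigl(\vartheta\,(\Lambda v-\Phi(v))\bigr).
\]
By Lemma \ref{lem:approx} and \eqref{eq:difference}, the norms of $\Phi(0)$ and $d\Phi(0)-\Lambda$ are $O(N^{-j})$ for all $j$. The second derivative of $\Phi$ is bounded by a power of $N$ on a ball of fixed radius. So there is an exponent $k_1\ge1$ such that, on this ball and for every $j$,
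\[
 \|\mathcal K(0)\|=O(N^{-j}),\qquad \|d\mathcal K(v)\|\le N^{k_1}\|v\|+O(N^{-j}).
\]
For large $N$, the map $\mathcal K$ is therefore a contraction of the ball of radius $N^{-k_1-1}$, and its fixed point satisfies $\|v\|=O(N^{-j})$ for all $j$. Applying $\Lambda$ to $v=\mathcal K(v)$ gives $\Phi(v)=0$ on $M_{1/N^2}$. By Remark \ref{rem:Phi} and Lemma \ref{lem:approx}(b), $G=\pi(u+v)$ is a smooth conformal minimal immersion on a neighborhood of $M$.

As $N\to\infty$, we have $G-F\to0$ in $\Cs^1$ off the layer, and $G(z)-\alpha(t,e^{2Nz})\to0$ uniformly on the layer. This gives (i)--(iii).

To prove (iv), choose $a>0$ so small that $p_0\in\mathring M_{-a}$ and $\dist_F(p_0,bM_{-a})>\dist_F(p_0,bM)-\epsilon/3$. Choose $b>0$ with $r_\alpha e^{-2b}<\epsilon/3$. A path from $p_0$ to $bM$ first reaches $bM_{-a}$, and $G\to F$ in $\Cs^1(M_{-a})$. Later it crosses a strip $-b\le\sigma\le0$. There $h^2G_z=\di_wU_0+o(1)$, so the length element of $G$ is at least $(2r_\alpha e^{2\sigma}-o(1))|d\sigma|$. The crossing adds a length of at least $r_\alpha(1-e^{-2b})-o(1)$, and (iv) follows.

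Suppose finally that $X\subset\R^n$ is a domain and $F$ is nonflat. Then there is a holomorphic map $\Psi\colon M'\times\C^k\to SO(n,\C)$, with $\Psi(\cdot,0)=I$, such that the periods of $\Psi(\cdot,\lambda)\di F$ over a homology basis in $\mathring M$ depend submersively on $\lambda$ at $0$. This is the period dominating spray of \cite[Section 3.2]{AFL}, built from the flows of the fields $z_i\di_{z_j}-z_j\di_{z_i}$. On the loops of the basis, $\di G-\di F=O(N^{-j})$ for all $j$. By the implicit function theorem, $\Psi(\cdot,\lambda_N)\di G$ has the same complex periods as $\di F$ for some $\lambda_N$ that is $O(N^{-j})$ for all $j$. Replace $G$ by
\[
 G(p_0)+2\Re\int_{p_0}\Psi(\cdot,\lambda_N)\di G .
\]
This is a conformal minimal immersion satisfying (v). Since $\di G=O(N)$, the change is $O(N^{-j})$ in $\Cs^1$ for all $j$, so (i)--(iv) remain valid.
\end{proof}

\section{Proof of Theorems \ref{th:main}, \ref{th:CY}, and \ref{th:boundary}}\label{sec:proofs}

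We first deal with the flux. Let $X$ be a domain in $\R^n$. A flat $F_0$ is a holomorphic immersion $M\to\C$ followed by an isometric embedding of $\C$. Approximating this embedding by Enneper surfaces makes $F_0$ nonflat and keeps its flux equal to zero. Nonflatness persists under close approximation on a compact set with interior. Every modification below is made by Theorem \ref{th:RH} or Lemma \ref{lem:gp}, and so it can be chosen to preserve the flux. We shall not mention this again.

\begin{proposition}[Lifting the boundary]\label{prop:lift}
Let $\tau$ be a smooth function on $X$ and $L\subset X$ a compact set. Assume that at each point of $L$ we have $d\tau\ne0$, and $\ker d\tau$ contains a $2$-plane on which $\Hess_\tau$ has positive trace. Then there are $r_0,c,C>0$ with the following property. Given a conformal minimal immersion $F\colon M\to X$, a continuous function $r\colon M\to[0,r_0]$, a compact set $K\subset\mathring M$, and $\epsilon>0$, there is a conformal minimal immersion $G\colon M\to X$ such that:
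\begin{itemize}
\item[\rm(a)] $\tau(G(\zeta))>\tau(F(\zeta))+c\,r(\zeta)^2-\epsilon$ for all $\zeta\in bM$ with $F(\zeta)\in L$;
\item[\rm(b)] $-\epsilon<\tau\circ G-\tau\circ F<Cr^2+\epsilon$ and $|G-F|<Cr+\epsilon$ on $M$;
\item[\rm(c)] $\|G-F\|_{1,K}<\epsilon$.
\end{itemize}
\end{proposition}

\begin{proof}
Near each point of $L$ there is a smooth section $j=(x,\theta,\omega)$ of $\Jc$ with
\[
 d\tau(\theta)=0,\qquad\Hess_\tau(\theta,\bar\theta)>0,\qquad \omega=-\frac{\Hess_\tau(\theta,\theta)}{2|\nabla\tau|^2}\nabla\tau .
\]
The choice of $\omega$ cancels the terms in $\xi^2$ and $\bar\xi^2$ in the Taylor expansion of $\tau$ along the discs of Lemma \ref{lem:discs}. Thus
\[
 \tau(\alpha_{j,r}(\xi))=\tau(x)+r^2\,\Hess_\tau(\theta,\bar\theta)|\xi|^2+O(r^3|\xi|^2).
\]
Cover $L$ by compact sets $L_1,\dots,L_k$ near which such sections $j_1,\dots,j_k$ exist. Choose functions $\chi_i\colon X\to[0,1]$, smooth and compactly supported in the domain of $j_i$, with $\chi_i=1$ near $L_i$. If $r_0$ is small, then for $x\in\supp\chi_i$ and $0<r\le2r_0$ the disc $\alpha=\alpha_{j_i(x),r}$ satisfies
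\begin{equation}\label{eq:growth}
 cr^2|\xi|^2\le\tau(\alpha(\xi))-\tau(x)\le C_1r^2,\qquad|\alpha(\xi)-x|\le C_1r .
\end{equation}
Decrease $r_0$ so that $\chi_i=1$ within distance $2kC_1r_0$ of $L_i$.

We construct $G_0=F,G_1,\dots,G_k=G$ in turn. The section $j_i\circ G_{i-1}$ is defined near the compact set $I=\{\zeta\in bM:G_{i-1}(\zeta)\in\supp\chi_i\}$. As the fibers of $\Jc$ are connected, it agrees on $I$ with a section of $G_{i-1}^*\Jc$ over all of $bM$. Along this section take the discs of Lemma \ref{lem:discs}, with radii given by a smooth positive function very close to $r\cdot(\chi_i\circ G_{i-1})$. Off $I$ these discs are as small as we please. By Remark \ref{rem:generic}, a slight perturbation of the section gives \eqref{eq:transverse}. Let $G_i$ be given by Theorem \ref{th:RH} with a very small tolerance.

By \eqref{eq:growth} and the uniform continuity of $r$ and $G_{i-1}$, the pair $G_{i-1},G_i$ satisfies (b) and (c) with $C_1$ in place of $C$ and an arbitrarily small error in place of $\epsilon$. It also satisfies the inequality in (a) wherever $\chi_i(G_{i-1}(\zeta))=1$. By the choice of $r_0$, this includes all $\zeta\in bM$ with $F(\zeta)\in L_i$. Adding the $k$ estimates proves the proposition with $C=kC_1$.
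\end{proof}

The next lemma takes the boundary across critical levels. The auxiliary function $\tau$ in its proof is adapted from \cite[Lemma 3.6]{ADFL19}.

\begin{lemma}\label{lem:proper}
Let $\rho$ be a Morse exhaustion function on $X$ that satisfies \eqref{eq:P} and has at most one critical point on each level. Let $K\subset\mathring M$ be compact, and let $F\colon M\to X$ be a conformal minimal immersion with $\rho\circ F>a$ on $M\setminus\mathring K$. For any $b\in\R$ and $\epsilon>0$ there is a conformal minimal immersion $G\colon M\to X$ with $\rho\circ G>b$ on $bM$ and
\begin{equation}\label{eq:class}
 \rho\circ G>a\ \text{ on }M\setminus\mathring K,\qquad\|G-F\|_{1,K}<\epsilon .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the set of conformal minimal immersions satisfying \eqref{eq:class}; it contains $F$. Suppose that $\sup_{G\in\mathcal G}\min_{bM}\rho\circ G$ is finite. After adding a constant to $\rho$ and $a$, we may assume that this supremum is $0$, so $a<0$. We shall reach a contradiction by finding $G'\in\mathcal G$ with $\rho\circ G'>0$ on $bM$.

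Assume first that $0$ is a regular value. Proposition \ref{prop:lift} applies to $\rho$ and $L=\{|\rho|\le\delta\}$ for small $\delta>0$. Take $G\in\mathcal G$ with $\rho\circ G>-\min\{\delta,cr_0^2/2\}$ on $bM$. One application of the proposition with $r\equiv r_0$ gives $G'$.

Assume now that $x_0$ is a critical point with $\rho(x_0)=0$. By the Morse lemma, $\rho=\frac12\sum\lambda_ix_i^2$ in coordinates centered at $x_0$ and orthonormal at $x_0$, where the $\lambda_i$ are the eigenvalues at $x_0$. Write $\rho=q_+(x'')-q_-(x')$ with $q_\pm$ positive definite. By \eqref{eq:P} we have $\lambda_{n-1}>0$, so $x'$ has at most $n-2$ components. Choose $\mu>1$ with $\mu\lambda_{n-2}+\lambda_{n-1}>0$. Fix a smooth function $\vartheta\colon\R\to[0,1]$ that vanishes near $-\infty$, equals $1$ on $[0,\infty)$, and satisfies $0\le\vartheta'\le(\mu-1)/2$.

For small $\delta\in(0,-a)$, define $\psi$ on $[0,\infty)$ by $\psi(0)=0$ and $\psi'(t)=\vartheta(\log(t/\delta))$. Then $\psi$ is convex and $\psi'+2t\psi''\le\mu$. There are numbers $0<t_0\le t_1<\delta$ such that $\psi=0$ on $[0,t_0]$ and $\psi(t)=t-t_1$ for $t\ge\delta$. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $[0,4\delta]$ and to $0$ on $[5\delta,\infty)$. Put
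\[
 \tau=\rho+t_1-\chi(q_+)\bigl(t_1+\psi(q_-)-q_-\bigr).
\]
The last term is supported in the chart, so $\tau$ is smooth on $X$, and $\rho\le\tau\le\rho+t_1$. Near each point of $\{\tau\le2\delta\}$, either $\tau=\rho+t_1$, or $\tau=q_+-\psi(q_-)$ and the point lies in $\{q_-\le\delta,\ q_+\le3\delta\}$. For small $\delta$ we claim the following.
\begin{itemize}
\item[(A)] The function $\tau$ satisfies \eqref{eq:P} on $\{0\le\tau\le2\delta\}$ and has no critical values in $(0,2\delta]$.
\item[(B)] We have $\{\tau\le0\}\subset\{\rho\le-t_0\}\cup\Sigma$, where $\Sigma=\{x''=0,\ q_-\le\delta\}$.
\end{itemize}
Both are clear where $\tau=\rho+t_1$ locally, so consider $\tau=q_+-\psi(q_-)$. This function vanishes at its critical points, and (B) follows from $\psi(t)\le\max\{t-t_0,0\}$. On the span of the last three coordinate vectors, its coordinate Hessian is diagonal with entries $\lambda,\lambda_{n-1},\lambda_n$. Here $\lambda=\lambda_{n-2}$ if $\lambda_{n-2}>0$, and $\mu\lambda_{n-2}\le\lambda\le0$ otherwise. So its traces on the $2$-planes of this $3$-space have a positive lower bound independent of $\delta$. As $\delta\to0$, the metric tends to the Euclidean one and $d\tau\to0$ on the set in question, so the same is true for the Riemannian Hessian. Every hyperplane contains a $2$-plane of this $3$-space. This proves (A).

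Take $G\in\mathcal G$ with $\rho\circ G>-t_0$ on $bM$. Since $\dim\Sigma\le n-2$, there are compactly supported diffeomorphisms $\Psi$ of $X$, arbitrarily $\Cs^2$ close to the identity, such that $\Psi(G(bM))$ misses $\Sigma$. Replace $\tau$ by $\tau\circ\Psi$. Then (A) and the inequality $\tau<\rho+\delta$ still hold, and (B) gives $\tau\circ G>0$ on $bM$.

Choose a compact set $K'\supset K$ in $\mathring M$ and $\delta'\in(0,\delta)$ such that $\tau\circ G>\delta'$ on $M\setminus\mathring K'$. Apply Proposition \ref{prop:lift} repeatedly to $\tau$, with $L=\{\delta'\le\tau\le2\delta\}$, $r\equiv r_0$, the compact set $K'$, and very small errors. At each step, boundary points in $L$ gain at least $cr_0^2/2$, and no point of $M$ loses more than the error. After a number of steps depending only on $\delta$ and $cr_0^2$, we obtain $G'$ with $\tau\circ G'>\delta$ on $bM$ and $\tau\circ G'>0$ on $M\setminus\mathring K'$. It is as close to $G$ in $\Cs^1(K')$ as we wish. Since $\rho>\tau-\delta$ and $-\delta>a$, we have $G'\in\mathcal G$ and $\rho\circ G'>0$ on $bM$.
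\end{proof}

We now increase the intrinsic radius. For $X=\R^n$, compare \cite[Lemma 4.1]{ADFL15}. Thanks to Theorem \ref{th:RH}(iv), we do not need the exposing of boundary points used there.

\begin{lemma}\label{lem:complete}
Let $F\colon M\to X$ be a conformal minimal immersion, $K\subset\mathring M$ a compact set, $p_0\in\mathring M$, and $b,\epsilon>0$. There is a conformal minimal immersion $G\colon M\to X$ with
\[
 \|G-F\|_{0,M}<\epsilon,\qquad\|G-F\|_{1,K}<\epsilon,\qquad\dist_G(p_0,bM)>b .
\]
It can be chosen injective on $bM$, and on $M$ if $n\ge5$.
\end{lemma}

\begin{proof}
We may assume that $\epsilon<1$ and that the points of $X$ within distance $\epsilon$ of $F(M)$ lie in a compact set. The constants below depend only on this set. Let $k$ be a large integer and $r=k^{-2/3}$. Choose pairwise disjoint sets $I_1,\dots,I_k\subset bM$, each consisting of one open arc in every boundary curve. We construct $G_0=F,G_1,\dots,G_k$ such that $\delta_i:=|G_i-F|<\epsilon$ on $M$.

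Given $G_{i-1}$, choose a section $j=(G_{i-1},\theta,0)$ of $G_{i-1}^*\Jc$ over $bM$ with
\begin{equation}\label{eq:orth}
 |\theta\cdot(G_{i-1}-F)|<r\quad\text{on }bM\setminus I_i .
\end{equation}
To do so, approximate $P(G_{i-1})(G_{i-1}-F)$ on the arcs $bM\setminus I_i$ by a nowhere vanishing section of $G_{i-1}^*TX$. Take an orthonormal pair orthogonal to that section, and extend the pair across $I_i$. By Remark \ref{rem:generic}, we may assume that the discs $\alpha_{j(\zeta),r}$ satisfy \eqref{eq:transverse} for $G_{i-1}$. Let $G_i$ be given by Theorem \ref{th:RH} with a very small tolerance.

The discs have the form $G_{i-1}(\zeta)+2r\Re(\theta\xi)+O(r^2)$. So Theorem \ref{th:RH}(i) and \eqref{eq:orth} give
\[
 \delta_i^2\le\delta_{i-1}^2+Cr^2\ \text{ on }bM\setminus I_i,\qquad \delta_i^2\le\delta_{i-1}^2+Cr\ \text{ on }I_i .
\]
Each boundary point lies in at most one of the sets $I_i$. Hence $\delta_i^2\le C(kr^2+r)$ on $bM$. By Theorem \ref{th:RH}(ii),
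\[
 \sup_M\delta_i\le\max\Bigl\{\sup_M\delta_{i-1},\ \sup_{bM}\delta_{i-1}+Cr\Bigr\}+r^2 .
\]
It follows that $\sup_M\delta_i\le\sqrt{C(kr^2+r)}+Cr+kr^2$. This is less than $\epsilon$ for large $k$, so the induction goes through.

By Theorem \ref{th:RH}(iv) with $r_\alpha=r/2$, each step increases the distance from $p_0$ to $bM$ by at least $r/3$. The total gain $k^{1/3}/3$ exceeds $b$ for large $k$. The estimate on $K$ follows from Theorem \ref{th:RH}(iii). Finally, $G_k$ is defined on a neighborhood of $M$, so Lemma \ref{lem:gp} gives the injectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Condition \eqref{eq:P} is open in the fine $\Cs^2$ topology. So there is an exhaustion function $\rho>0$ as in Lemma \ref{lem:proper}. Fix $\epsilon_0>0$, a compact set $K_0\subset\mathring M$, and a point $p_0\in\mathring K_0$. We construct conformal minimal immersions $F_j\colon M\to X$, compact sets $K_j$ exhausting $\mathring M$ with $K_{j-1}\subset\mathring K_j$, and numbers $0<\epsilon_j<\epsilon_{j-1}/2$, such that for $j\ge1$:
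\begin{itemize}
\item[(i$_j$)] $\|F_j-F_{j-1}\|_{1,K_{j-1}}<\epsilon_{j-1}$;
\item[(ii$_j$)] $\rho\circ F_j>j-1$ on $M\setminus\mathring K_{j-1}$, and $\rho\circ F_j>j$ on $M\setminus\mathring K_j$;
\item[(iii$_j$)] $\dist_{F_j}(p_0,M\setminus\mathring K_j)>j$;
\item[(iv$_j$)] $F_j$ is an embedding if $n\ge5$.
\end{itemize}
To get $F_j$, apply Lemma \ref{lem:proper} to $F_{j-1}$ with $K=K_{j-1}$, $a=j-1$, and $b=j$, and then apply Lemma \ref{lem:complete}. Conditions (ii$_j$) and (iii$_j$) hold for any sufficiently large smoothly bounded compact domain $K_j\subset\mathring M$.

Next choose $\epsilon_j$ so small that the points of $X$ within distance $2\epsilon_j$ of $F_j(K_j)$ form a compact set, and that every map $G\colon K_j\to X$ with $\|G-F_j\|_{1,K_j}\le2\epsilon_j$ has the following properties. It is an immersion, and an embedding if $n\ge5$. It satisfies $\rho\circ G>j-1$ on $K_j\setminus\mathring K_{j-1}$ and $\dist_G(p_0,bK_j)>j$.

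The sequence converges in $\Cs^1$ on compact sets to a map $F\colon\mathring M\to X$ with $\|F-F_j\|_{1,K_j}\le2\epsilon_j$ for all $j\ge0$. The limit is conformal and weakly harmonic of class $\Cs^1$, hence smooth. By the choice of the $\epsilon_j$, it is a complete immersion, injective if $n\ge5$, and $\rho\circ F>j$ outside $K_j$ for every $j$. Thus $F$ is proper, and it is an embedding if $n\ge5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:CY}]
Run the same induction with Lemma \ref{lem:complete} alone, omitting the conditions on $\rho$. We can then require in addition that $\|F_j-F_{j-1}\|_{0,M}<\epsilon_{j-1}$ and that $F_j$ be injective on $B$, where $B=M$ if $n\ge5$ and $B=bM$ otherwise. Take $\epsilon_0$ small, and take $\epsilon_j$ so small that $|F_j(p)-F_j(p')|>5\epsilon_j$ for all $p,p'\in B$ at distance at least $1/j$. The sequence converges uniformly to a continuous map $F\colon M\to X$ with $\|F-F_j\|_{0,M}\le2\epsilon_j$. So $F$ is injective on $B$. As before, it is a complete conformal minimal immersion on $\mathring M$.
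\end{proof}

\begin{proof}[Proof of Theorem \ref{th:boundary}]
Let $\tau$ be a smooth function on $X$ with $D=\{\tau<0\}$ that equals the signed distance near $bD$. For small $\delta>0$, the set $L=\{x\in\overline D:\tau(x)\ge-\delta\}$ is the collar of width $\delta$. By the curvature assumption, it satisfies the hypothesis of Proposition \ref{prop:lift}. Let $r_0,c,C$ be the resulting constants, with $c\le C$. Fix $\mu>0$ with $C\mu\le1/2$ and $\mu\delta\le r_0^2$.

Let $F\colon M\to D$ be a conformal minimal immersion with $m(F):=\max_{bM}|\tau\circ F|\le\delta$. Apply Proposition \ref{prop:lift} with
\[
 r^2=\mu\min\{|\tau\circ F|,\ m(F)\},
\]
and then Lemma \ref{lem:complete}, both with small errors. The resulting map $G$ satisfies
\[
 G(M)\subset D,\qquad m(G)\le(1-c\mu/2)\,m(F),\qquad\|G-F\|_{0,M}\le2C\sqrt{\mu\, m(F)} .
\]
Use this as the inductive step in the proof of Theorem \ref{th:main}, keeping conditions (i$_j$) and (iii$_j$) and taking $2\epsilon_j$ smaller than the Euclidean distance from $F_j(M)$ to $bD$. The numbers $m(F_j)$ decrease geometrically. So $F_j$ converges uniformly to a continuous map $F\colon M\to\overline D$ with $F(bM)\subset bD$ and $\|F-F_0\|_{0,M}\le C'\sqrt{m(F_0)}$. Its restriction to $\mathring M$ is a complete conformal minimal immersion with values in $D$, and it is therefore proper. Riemannian and Euclidean distances are comparable on $\overline D$, so the stated estimate follows.

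If $D$ is partially minimally convex and $m>\delta$, we first use Lemma \ref{lem:proper}, with $D$ in place of $X$, to move the boundary into $L$. In this case the estimate holds with a larger constant because $\overline D$ is compact.
\end{proof}

\end{document}
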